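# Magnetic symmetrization: optimizers of the magnetic interpolation inequalities and global minimality of type I vortices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dolbeault, Esteban, Laptev and Loss asked whether the optimizers of the Gagliardo–Nirenberg inequality with a constant magnetic field are radial. We prove that they are, for every exponent and every field strength, and we prove cylindrical symmetry in dimension three. We then extend the method to a magnetic field that is itself an unknown. For every type I coupling and every degree $n\ge1$, the symmetric $n$-vortex is the unique global minimizer of the Ginzburg–Landau energy on the plane, up to translation and gauge.

## 1. Results

We write $\nabla_A=\nabla-iA$ and $H^1_A=\{\psi\in L^2:\nabla_A\psi\in L^2\}$. Split $\mathbb R^d=\mathbb R^k_x\times\mathbb R^\ell_y$ with $k\ge2$ even and $\ell\ge0$. Put $r=|x|$ and
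$$Jx=(-x_2,x_1,\dots,-x_k,x_{k-1}),\qquad \mathcal B_A=\sum_{j=1}^{k/2}(\partial_{2j-1}A_{2j}-\partial_{2j}A_{2j-1}).$$
For $b>0$, the potential $A_b=(bJx,0)$ gives a constant field of strength $B=2b$, and $\mathcal B_{A_b}=kb$. In dimensions two and three, every nonzero constant field has this form with $k=2$, up to an isometry and a gauge.

### 1.1. The interpolation inequalities

For $d=2,3$, Dolbeault, Esteban, Laptev and Loss [5] study the best constants in
$$\|\nabla_{A_b}\psi\|_2^2+\alpha\|\psi\|_2^2\ge\mu_B(\alpha)\|\psi\|_p^2,\qquad 2<p<\tfrac{2d}{d-2},\quad \alpha>-kb,\tag{1}$$
$$\|\nabla_{A_b}\psi\|_2^2+\beta\|\psi\|_p^2\ge\nu_B(\beta)\|\psi\|_2^2,\qquad 1<p<2,\quad\beta>0.\tag{2}$$
The optimizers of (1) are the ground states of the magnetic nonlinear Schrödinger equation, constructed by Esteban and Lions [7].

For $d=2$, the paper [5] gives close upper and lower bounds for these constants. It asks in §5.5 whether equality in (1) is attained by radial functions. Bonheure, Nys and Van Schaftingen [2] proved symmetry and uniqueness when $\alpha>0$ and $B/\alpha$ is sufficiently small. They describe the case of an arbitrary field as completely open.

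**Theorem 1.** Let $b>0$, and let the parameters be as in (1) or (2).

(a) Every optimizer has the form
$$\psi(x,y)=e^{i\theta_0}\,e^{ib\,Jx_0\cdot x}\,v(x-x_0,y-y_0),$$
where $v\ge0$ depends only on $|x|$ and $|y|$. Moreover, $-\partial_rv>brv$ wherever $r>0$ and $v>0$.

(b) Let $d=2$ and $p>2$. Then $v$ is a multiple of the unique positive radial decaying solution $Q_\alpha$ of
$$-\Delta Q+(b^2|x|^2+\alpha)Q=Q^{p-1},$$
and $\mu_B(\alpha)=\|Q_\alpha\|_p^{p-2}$.

(c) Inequalities (1) and (2) hold with the same constants when $A_b$ is replaced by any $C^1$ potential $A$ with $\mathcal B_A\ge kb$.

In particular, the radial upper bounds computed in [5, §5.2] are the exact constants. The uniqueness of $Q_\alpha$ among positive radial decaying solutions, for all $p>2$ and $\alpha>-2b$, is a known ODE result [10, 18], which we use only in (b).

### 1.2. Ginzburg–Landau vortices

For $\psi\in H^1_{\rm loc}(\mathbb R^2;\mathbb C)$ and $A\in H^1_{\rm loc}(\mathbb R^2;\mathbb R^2)$, let
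$$E(\psi,A)=\int_{\mathbb R^2}|\nabla_A\psi|^2+(\operatorname{curl}A)^2+U(|\psi|),\qquad U(t)=\frac\lambda4(1-t^2)^2.$$
The degree of a finite-energy pair is
$$\deg(\psi,A)=\frac1{2\pi}\int\operatorname{curl}\big(A+\operatorname{Im}(\bar\psi\nabla_A\psi)\big).$$
The integrand is integrable (see §5.1). For smooth pairs with $|\psi|\to1$, this is the winding number of $\psi$ at infinity.

Symmetric critical points of every degree, called $n$-vortices, exist for all $\lambda>0$ [1]. The following was known about them.

- For $\lambda=1$, Taubes classified the minimizers of degree $n\geq1$. They form a $2n$-parameter family [11].
- Jaffe and Taubes [11] conjectured that all $n$-vortices are stable in the type I regime $\lambda<1$. Gustafson and Sigal [9] proved linearized stability.
- Rivière [17] treated the minimization problem for very large $\lambda$.
- Murakami [15] recently proved uniqueness within the symmetric class.

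To my knowledge, global minimality in the type I regime was open.

**Theorem 2.** Let $0<\lambda<1$ and let $n\ge1$ be an integer. The infimum $E_n$ of $E$ over all finite-energy pairs of degree $n$ is attained. Up to translations and gauge transformations, the only minimizer is
$$\psi_n=f_n(r)e^{in\theta},\qquad A_n=\frac{n-a_n(r)}r\,e_\theta,$$
where $f_n$ increases from $0$ to $1$ and $a_n$ decreases from $n$ to $0$. Moreover, $E_n/n$ is strictly decreasing, so that $E_{n+n'}<E_n+E_{n'}$.

Negative degrees follow by conjugation. The range of $\lambda$ is sharp for $n\ge2$: uniqueness fails at $\lambda=1$, and the $n$-vortex is unstable for $\lambda>1$ [9].

### 1.3. The method

Theorem 1 rests on a magnetic Pólya–Szegő inequality. A star denotes symmetric decreasing rearrangement in $x$.

**Theorem 3.** For each $b>0$ there is a map $\psi\mapsto\psi^\sharp$ on $L^2(\mathbb R^d)$ such that $\psi^\sharp\ge0$, the function $e^{b|x|^2/2}\psi^\sharp$ is radial and nonincreasing in $x$, and the following hold.

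(a) $\|\psi^\sharp\|_2=\|\psi\|_2$. Also $\|\psi^\sharp\|_p\ge\|\psi\|_p$ for $2<p<\infty$, and $\|\psi^\sharp\|_p\le\|\psi\|_p$ for $1<p<2$. For $W\ge0$ vanishing at infinity, $\int W|\psi|^2\le\int W^*(\psi^\sharp)^2$.

(b) If $A\in C^1$, $\mathcal B_A\ge kb$ and $\psi\in H^1_A$, then
$$\|\nabla_A\psi\|_2^2\ \ge\ \int|\nabla\psi^\sharp|^2+b^2|x|^2(\psi^\sharp)^2\ =\ \|\nabla_{A_b}\psi^\sharp\|_2^2 .$$

We start from the Loss–Thaller inequality ([13]; [5, Proposition 4.1]), which contains a free constant $c\in[0,1]$, and let $c$ depend on the level of $|\psi|$. This bounds the energy below by a relaxed radial functional. The main work is to show that the relaxation loses nothing, and to settle the equality cases.

The idea of combining the flux through level sets with isoperimetry is due to Erdős [6], who used it for the magnetic Faber–Krahn inequality. The quotient of $|\psi|^*$ by a Gaussian appears in Nicola and Tilli [16].

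Wu and Zhang [19] recently proved axial symmetry of magnetopolaron ground states, also by a symmetrization transverse to the field. I therefore claim no priority for Theorem 3 with a constant field and $k=2$. Their rigidity step uses the strict Riesz inequality for the Coulomb term, which is not available for local nonlinearities. The main new results here are Theorems 1 and 2.

We do not treat $\lambda>1$, constant fields with unequal nonzero frequencies in $d\ge4$, or uniqueness of the profile $v$ when $d\ge3$ or $p<2$.

## 2. Three tools

**Rearrangement.** For $0\le u\in H^1(\mathbb R^k)$, let $m_u$ be the image of the measure $|\nabla u|^2dx$ under $u$. Applying the Pólya–Szegő inequality to $G(u)$, where $G(t)=|Z\cap(0,t)|$ and $Z$ is a Borel set, gives
$$m_u\ge m_{u^*}.\tag{3}$$
We also use the Brothers–Ziemer theorem [3]: *if $\|\nabla u\|_2=\|\nabla u^*\|_2$ and $\nabla u^*\neq0$ a.e. on $\{0<u^*<\operatorname{ess\,sup}u\}$, then $u$ is a translate of $u^*$.*

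**The relaxed integrand.** For $s\ge0$ and $z\in\mathbb R$, put
$$K(s,z)=2sz+(s-z)_+^2 .$$
Then $s^2=K(s,0)\le K(s,z)\le s^2+z^2$, with equality on the right exactly when $s\ge z$. For $z\ge0$, $K$ is nondecreasing in $z$, and
$$K(s,z)=\max_{0\le c\le1}\big[(1-c^2)s^2+2csz\big].\tag{4}$$
When $s>0$, the maximum is attained at $c=\min(1,z/s)$.

We will choose $c$ as a function of the level. If $f$ is monotone, then a value taken at a point where $f'\ne0$ is taken nowhere else. So any Borel function on $\{f'\neq0\}$ can be written as $c(f(r))$ with $c$ Borel. We set $c=0$ at all other levels.

**A divergence identity.** Let $\psi\in H^1_{\rm loc}(\mathbb R^k)$. Assume that $A\in C^1$, or that $k=2$ and $A\in H^1_{\rm loc}$. Put
$$u=|\psi|,\qquad Y=u^{-1}J\operatorname{Im}(\bar\psi\nabla_A\psi),$$
with $Y=0$ where $u=0$. Then $|\nabla_A\psi|^2=|\nabla u|^2+|Y|^2$ a.e. For any bounded Borel function $c$, it follows that
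$$|\nabla_A\psi|^2=|Y+c(u)\nabla u|^2+(1-c(u)^2)|\nabla u|^2-2c(u)\nabla u\cdot Y.\tag{5}$$

**Lemma 4.** Let $\Phi(t)=\int_0^t\tau c(\tau)\,d\tau$. In the sense of distributions,
$$\operatorname{div}\Big(\frac{\Phi(u)}u\,Y\Big)=c(u)\nabla u\cdot Y+\mathcal B_A\,\Phi(u).$$

*Proof.* First let $\psi,A$ be smooth and $c\in C_c^\infty(0,\infty)$. Both sides vanish near the zeros of $\psi$. Elsewhere we have locally $\psi=ue^{i\chi}$ and $Y/u=J(\nabla\chi-A)$. This field has divergence $\mathcal B_A$, which gives the identity.

For such $c$, the terms involving $Y$ are linear or quadratic in $\nabla_A\psi$, with coefficients that are bounded continuous functions of $\psi$. So the identity extends to general $\psi,A$ by mollification.

Finally, approximate a general $c$ boundedly and almost everywhere by functions in $C_c^\infty(0,\infty)$. Since $\nabla u=0$ a.e. on the preimage of a null set, dominated convergence applies. ∎

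## 3. Proof of Theorem 3

In Steps 1–4 we take $\ell=0$ and write $u=|\psi|$.

**Step 1: construction and proof of (a).** Let
$$g=(b/\pi)^{k/4}e^{-br^2/2},\qquad\sigma(r)=\int_{|x|<r}g^2 .$$
Define a continuous nondecreasing function $M$ on $[0,1]$ by
$$M(\sigma(r))=\int_{|x|<r}(u^*)^2 .$$
Its least concave majorant $\widehat M$ is continuous and nondecreasing, and agrees with $M$ at $0$ and $1$. Set
$$\psi^\sharp=v=g\,\hat h,\qquad \hat h(r)=\widehat M'(\sigma(r))^{1/2}.$$
Then $\hat h$ is nonincreasing, $\|v\|_2=\|u\|_2$, and
$$\int_{|x|<r}v^2\ge\int_{|x|<r}(u^*)^2\quad\text{for all }r.\tag{6}$$
The assertion about $W$ follows from (6), the Hardy–Littlewood inequality and the layer-cake formula.

Applying (6) to the ball $\{(u^*)^2>\tau\}$ gives
$$D(\tau):=\int(v^2-\tau)_+-\int(u^2-\tau)_+=\int\min(u^2,\tau)-\int\min(v^2,\tau)\ \ge0.$$
Up to a positive constant, $t^{p/2}$ equals $\int_0^\infty(t-\tau)_+\tau^{p/2-2}d\tau$ if $p>2$, and $\int_0^\infty\min(t,\tau)\tau^{p/2-2}d\tau$ if $p<2$. This proves the norm inequalities.

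If the two norms are finite and equal, then $D\equiv0$, so $u$ and $v$ are equimeasurable. Thus
$$\|v\|_p=\|u\|_p<\infty\ \text{ for some }p\ne2\quad\Longrightarrow\quad v=u^*.\tag{7}$$

**Step 2: the map is an $L^2$ contraction.** We first show that it preserves order on nonnegative functions. For $t>0$, the set $\{\widehat M'\ge t\}$ is, up to a null set, the interval from $0$ to the largest maximizer of $M(\sigma)-t\sigma$. If $u_1\le u_2$, then $M_2-M_1$ is nondecreasing. So the largest maximizer for $M_2$ is at least that for $M_1$, and $u_1^\sharp\le u_2^\sharp$.

The map is also positively homogeneous and preserves the $L^2$ norm. As in Crandall and Tartar [4], for any $u_1,u_2\ge0$ and $t>0$ we obtain
$$\int\min(u_1^2,tu_2^2)=\int\big(\min(u_1,\sqrt t\,u_2)^\sharp\big)^2\le\int\min\big((u_1^\sharp)^2,t(u_2^\sharp)^2\big).$$
Now $\int_0^\infty\min(u_1^2,tu_2^2)\,t^{-3/2}dt=4u_1u_2$. Hence $\int u_1u_2\le\int u_1^\sharp u_2^\sharp$, and
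$$\|u_1^\sharp-u_2^\sharp\|_2\le\|u_1-u_2\|_2.\tag{8}$$

**Step 3: the relaxed lower bound.** Let $s=-\partial_ru^*$ and $0\le c\le1$. The vector field in Lemma 4 is integrable, $\nabla u\cdot Y$ is integrable, and $\mathcal B_A\Phi(u)\ge0$. Testing with cutoffs gives
$$-\int c(u)\nabla u\cdot Y=\int\mathcal B_A\Phi(u)\ge kb\int\Phi(u^*)=\int c(u^*)\,s\,br\,u^*.$$
The last equality is Fubini's theorem in polar coordinates. With $c=1$ it reads $2\int s\,br\,u^*=kb\|u\|_2^2$.

Choose $c(u^*(r))=\min(1,bru^*/s)$ where $s>0$. By (4) and (5),
$$\begin{aligned}\|\nabla_A\psi\|_2^2\ \ge\ &kb\|u\|_2^2+\int(s-bru^*)_+^2\\&+\int|Y+c(u)\nabla u|^2+\int(1-c^2)\,d(m_u-m_{u^*}).\end{aligned}\tag{9}$$
By (3), both terms on the second line are nonnegative.

**Step 4: the energy of $v$.** The function $h=u^*/g$ is locally absolutely continuous on $(0,\infty)$, and $M'(\sigma(r))=h(r)^2$. Let
$$C=\{r>0:\widehat M(\sigma(r))=M(\sigma(r))\}.$$
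At a point of $C$, any supporting line of $\widehat M$ is tangent to $M$. On each complementary interval, $\widehat M$ is affine. So $\hat h$ is continuous, equals $h$ on $C$, and is constant on each complementary interval.

In particular, $h'$ has integral zero over each complementary interval whose endpoints lie in $C$. It follows that $\hat h$ is locally absolutely continuous, with $\hat h'=h'1_C$. Since $\hat h'\le0$,
$$|\nabla v+bxv|=g|\hat h'|\le g\,(-h')_+=(s-bru^*)_+ .$$
The origin is removable because $k\ge2$, so $v\in H^1_{\rm loc}$. For compactly supported real $\phi\in H^1$ we have
$$\int|\nabla\phi|^2+b^2r^2\phi^2=kb\int\phi^2+\int|\nabla\phi+bx\phi|^2.$$
Apply this to cutoffs of $v$ and use Fatou's lemma. This gives
$$\int|\nabla v|^2+b^2r^2v^2\le kb\|u\|_2^2+\int(s-bru^*)_+^2.\tag{10}$$
Together, (9) and (10) prove (b).

**Step 5: $\ell>0$.** Apply the construction for each fixed $y$. Part (a) and the estimate for the $x$-derivatives follow by integration in $y$. Applying (8) to difference quotients in $y$, and then the diamagnetic inequality, gives
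$$\|\nabla_yv\|_2\le\|\nabla_yu\|_2\le\|(\nabla_y-iA_y)\psi\|_2.\tag{11}$$
This completes the proof. ∎

## 4. Proof of Theorem 1

Part (c) follows by applying (1) or (2) to $\psi^\sharp$. We prove (a) and then (b).

**Step 1: facts about any optimizer.** An optimizer solves $-\Delta_{A_b}\psi=N(|\psi|)\psi$. Here $N(t)=\gamma t^{p-2}-\alpha$ in case (1), and $N(t)=\nu_B(\beta)-\gamma t^{p-2}$ in case (2), with $\gamma>0$. In both cases $N'>0$. By elliptic regularity, $\psi\in C^1(\mathbb R^d)$ and $\psi$ is real analytic on $\{\psi\ne0\}$.

This set is connected. Otherwise $\psi=\psi_1+\psi_2$, with nonzero pieces in $H^1_{A_b}$ that live on disjoint open sets. The quadratic terms are additive. But $\|\psi\|_p^2$ is strictly less than $\|\psi_1\|_p^2+\|\psi_2\|_p^2$ if $p>2$, and strictly greater if $p<2$. Adding the inequalities for $\psi_1$ and $\psi_2$ would contradict equality for $\psi$.

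Now fix an optimizer $\psi$, and put $u=|\psi|$ and $v=\psi^\sharp$. By Theorem 3, $v$ is an optimizer, $\|v\|_p=\|u\|_p$, and the magnetic energies agree. So equality holds in (11). Moreover, for a.e. $y$ we have $v(\cdot,y)=u(\cdot,y)^*$ by (7), and the second line of (9) vanishes.

**Step 2: strict monotonicity.** On $\{v>0\}$, the function $h=v/g$ solves
$$-\Delta h+2br\,\partial_rh=(N(v)-kb)h.$$
We know that $\zeta=-\partial_rh\ge0$, that is, $\partial_rv\le-brv$. Differentiating in $r$ gives, on $\{v>0,\ r>0\}$,
$$-\Delta\zeta+2br\,\partial_r\zeta+\Big(\frac{k-1}{r^2}+(k+2)b-N(v)\Big)\zeta=-N'(v)\,h\,\partial_rv>0.$$
A zero of $\zeta$ would be a minimum, and there the left side would be nonpositive. Therefore $-\partial_rv>brv$ on this set.

**Step 3: the modulus.** By Step 2, the function $c$ in (9) is everywhere less than $1$. Hence $m_u=m_{u^*}$ on almost every slice. The Brothers–Ziemer theorem gives
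$$u(x,y)=v(x-\xi(y),y)\quad\text{for a.e. }y.\tag{12}$$

Suppose $\ell>0$. The set $\mathcal O=\{y:u(\cdot,y)\not\equiv0\}$ is open and connected by Step 1. The bound $v(x,y)\le v(0,y)e^{-br^2/2}$ shows that $\xi$ is locally bounded on $\mathcal O$. By continuity, (12) extends to every $y\in\mathcal O$.

The point $\xi(y)$ is the only critical point of $u(\cdot,y)$ at which $u>0$. It is nondegenerate, by the same Gaussian bound. So $\xi$ is smooth on $\mathcal O$ by the implicit function theorem.

Differentiate (12) in $y$. The cross terms are odd in $x-\xi(y)$, so for a.e. $y\in\mathcal O$,
$$\int|\nabla_yu|^2dx=\int|\nabla_yv|^2dx+\frac{|D\xi(y)|^2}k\int|\nabla_xv|^2dx .$$
Outside $\mathbb R^k\times\mathcal O$, both $u$ and $v$ vanish a.e. Equality in (11) therefore forces $\xi$ to be constant.

**Step 4: the phase.** The magnetic translations $\psi\mapsto e^{ibJx_0\cdot x}\psi(x-x_0,y)$ preserve (1) and (2), so we may assume that $u=v$. Since the second line of (9) vanishes,
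$$Y=-c(v)\nabla_xv=bxv .$$
Writing $\psi=ve^{i\chi}$ locally, we also have $Y=v(J\nabla_x\chi+bx)$. Thus $\nabla_x\chi=0$. Equality in (11) gives $\nabla_y\chi=0$. As $\{v>0\}$ is connected, the phase is constant.

**Step 5: symmetry in $y$.** We use the reflection argument of Lopes [12]. Take a hyperplane $\{y\cdot e=t\}$ that bisects $\int v^p$. The two even reflections of $v$ have the same $L^p$ norm as $v$, and their quadratic terms average to those of $v$. So both are optimizers.

Let $v_1$ be one of them. By analyticity, $v=v_1$ on some component $Z$ of $\{v>0\}\cap\{v_1>0\}$. Both functions vanish on $\partial Z$. Since their positivity sets are connected, both sets equal $Z$. Hence $v=v_1$.

Apply this in $\ell$ orthogonal directions. After a translation, $v(x,-y)=v(x,y)$. Every hyperplane $\{y\cdot e=0\}$ now bisects $\int v^p$, so $v$ is radial in $y$. This proves (a).

**Step 6: proof of (b).** By Theorem 3, the best constant is an infimum over real functions in the form domain of $-\Delta+b^2|x|^2$. For $d=2$ this domain embeds compactly in $L^2\cap L^p$, so an optimizer exists.

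Its profile $v$ is positive by the strong maximum principle, and it decays. A multiple of $v$ solves the equation in (b), and so equals $Q_\alpha$. Multiplying that equation by $Q_\alpha$ and integrating gives $\mu_B(\alpha)=\|Q_\alpha\|_p^{p-2}$. ∎

### Two consequences

**Corollary 5 (sharp magnetic Keller inequality).** Let $d=2$, $1<q<\infty$, $p=2q/(q-1)$ and $\alpha>-B$. Suppose that $A\in C^1$, $\operatorname{curl}A\ge B$, and $V$ is real with $\|V\|_q\le\|Q_\alpha\|_p^{p-2}$. Then
$$-\Delta_A+V\ge-\alpha .$$
For $A=A_b$, the number $-\alpha$ is an eigenvalue if and only if $V$ is a translate of $-Q_\alpha^{p-2}$.

*Proof.* Combine Theorem 1 with Hölder's inequality $\int V|\psi|^2\ge-\|V\|_q\|\psi\|_p^2$ and its equality case. ∎

Next consider the rotating attractive Gross–Pitaevskii energy
$$\mathcal E_\Omega(\psi)=\int_{\mathbb R^2}|\nabla\psi|^2+|x|^2|\psi|^2-\Omega\,Jx\cdot\operatorname{Im}(\bar\psi\nabla\psi)-\gamma|\psi|^4,\qquad\|\psi\|_2=1 .$$
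Let $\gamma>0$ lie below the collapse threshold. Then $\mathcal E_0$ has minimizers, and they are positive and radial up to a constant phase. Guo, Luo and Yang [8] proved that rotation creates no vortices when $\gamma$ is close to the threshold.

**Corollary 6.** For every such $\gamma$ and every $0\le\Omega<2$, the minimizers of $\mathcal E_\Omega$ are exactly those of $\mathcal E_0$.

*Proof.* Theorem 3 with $b=1$ gives $\mathcal E_2(\psi)\ge\mathcal E_0(\psi^\sharp)\ge\min\mathcal E_0$. Now use $\mathcal E_\Omega=(1-\frac\Omega2)\mathcal E_0+\frac\Omega2\mathcal E_2$, and note that $\mathcal E_\Omega=\mathcal E_0$ on real functions. ∎

## 5. Proof of Theorem 2

Here the field must be rearranged together with $\psi$, and there is no fixed Gaussian to compare with. We reduce to a relaxed radial problem, and then show that the relaxation is inactive at its minimizers.

Let $\mathcal R_n$ be the set of pairs $(f,a)$ of locally absolutely continuous functions on $(0,\infty)$ such that

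- $f$ is nondecreasing and $0\le f\le1$;
- $a$ is bounded and $a(0+)=n$;
- $\int_0^\infty\big(f'^2+(a'/r)^2+U(f)\big)r\,dr<\infty$.

Note that $f(\infty)=1$. Define
$$I(f,a)=nf(0+)^2+\int_0^\infty\Big[K\Big(f',\frac{af}r\Big)+\Big(\frac{a'}r\Big)^2+U(f)\Big]r\,dr .$$
The first term makes $I$ lower semicontinuous. Put
$$w=\Big(f'-\frac{af}r\Big)_+,\qquad\kappa=-\frac{a'}r-\frac{1-f^2}2 .$$
Integrating $2aff'$ by parts gives the Bogomolny form
$$I(f,a)=n+\int_0^\infty\Big[w^2+\kappa^2-\frac{1-\lambda}4(1-f^2)^2\Big]r\,dr.\tag{13}$$
By the properties of $K$, truncating $a$ to $[0,n]$ does not increase $I$.

### 5.1. Reduction to the relaxed problem

Let $(\psi,A)$ have finite energy and degree $n$, and write $\mathcal B=\operatorname{curl}A$. By Lemma 4 with $c=2$, the integrand in the definition of the degree is $(1-u^2)\mathcal B-2\nabla u\cdot Y$. It is integrable by the Cauchy–Schwarz inequality.

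Let $c$ be a bounded Borel function that vanishes on $[1,\infty)$, and put $\Psi(t)=\int_t^\infty\tau c(\tau)\,d\tau$. We claim that
$$\int\Psi(u)\mathcal B-c(u)\nabla u\cdot Y=2\pi n\Psi(0).\tag{14}$$
Apply Lemma 4 with $2\Psi(0)-c$ in place of $c$. Then $\Phi(t)=\Psi(t)-\Psi(0)(1-t^2)$, and $|\Phi(t)|\le C\min(t,1)|1-t^2|$. So the vector field and its divergence are both integrable. The divergence therefore has integral zero, which is (14).

Taking $c=2$ on $[0,1)$ shows that replacing $\psi$ by $\psi/\max(1,u)$ preserves the degree. This replacement lowers the energy, strictly unless $u\le1$. So we assume $u\le1$. Taking $c=1_{[0,\delta)}$ with $\delta$ small shows that $\operatorname{ess\,inf}u=0$.

We have $1-u\in H^1$. Put
$$f=1-(1-u)^*.$$
Then $f(0+)=0$, and $u$ and $f$ have the same distribution on $[0,1)$. Also $m_u\ge m_f$, by (3) applied to $1-u$.

To rearrange the field, consider the closed subspace of $L^2$ formed by the functions $\varphi(u)$ with $\varphi$ Borel and $\varphi(1)=0$. Let $\varphi_0(u)$ be the orthogonal projection of $\mathcal B$ on this subspace, and set
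$$a(r)=n-\int_0^r\varphi_0(f(\rho))\,\rho\,d\rho .$$
By equimeasurability,
$$2\pi\int_0^\infty(a'/r)^2\,r\,dr=\int\varphi_0(u)^2\le\int\mathcal B^2 .$$
If $c$ vanishes near $1$, then $\Psi(f)$ has bounded support, and
$$\int\Psi(u)\mathcal B=-2\pi\int_0^\infty\Psi(f)\,a'\,dr=2\pi n\Psi(0)-2\pi\int_0^\infty c(f)ff'a\,dr .$$
Comparing with (14) gives
$$-\int c(u)\nabla u\cdot Y=2\pi\int_0^\infty c(f)\,f'\,\frac{af}r\;r\,dr.\tag{15}$$

Choose $c(f(r))=\min\big(1,a_+f/(rf')\big)$ where $f'>0$. To obtain (15) for this $c$, apply it to $c\,1_{[0,1-\varepsilon]}$ and let $\varepsilon\to0$. Dominated convergence applies on the left, and monotone convergence on the right.

Let $\bar a=\min(a_+,n)$. Then $(f,\bar a)\in\mathcal R_n$, and (4), (5) and (15) give
$$E(\psi,A)\ \ge\ 2\pi I(f,\bar a)+\int|Y+c(u)\nabla u|^2+\int(1-c^2)\,d(m_u-m_f).\tag{16}$$

### 5.2. The relaxed problem has a minimizer

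**Lemma 7.** The functional $I$ attains its minimum on $\mathcal R_n$ at a pair with $0\le a\le n$, and $\min I<n$.

*Proof.* Take a minimizing sequence with $0\le a_j\le n$. Since $K(s,z)\ge s^2$, the functions $f_j'$, $a_j'/r$ and $1-f_j$ are bounded in $L^2(r\,dr)$. In particular, $|a_j(r)-n|\le Cr$. Along a subsequence, these functions converge weakly, and $(f_j,a_j)$ converges locally uniformly on $(0,\infty)$ to some $(f,a)\in\mathcal R_n$.

Let $I_R$ be defined like $I$, with the integral restricted to $(0,R)$. Then $I=\sup_RI_R$. Integration by parts gives
$$I_R=a(R)f(R)^2+\int_0^R\Big[w^2-\frac{a'}rf^2+\Big(\frac{a'}r\Big)^2+U(f)\Big]r\,dr .$$
The terms $w^2$ and $(a'/r)^2$ are lower semicontinuous by convexity, and the other terms converge. So $(f,a)$ is a minimizer.

For the strict bound, take $1-f^2=\varepsilon(1-r^2)_+$, and define $a$ by $\kappa=0$ and $a(0)=n$. For small $\varepsilon>0$ we have $w=0$. Then (13) gives $I<n$. ∎

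### 5.3. The relaxation is inactive

This is the central step, and it depends on $\lambda<1$.

**Lemma 8.** Let $(f,a)$ minimize $I$, with $0\le a\le n$. Then $f'\ge af/r$ a.e., with strict inequality on $\{0<f<1\}$.

*Proof.* Define
$$H=\kappa+\frac{1-\lambda}2(1-f^2),\qquad P(r)=\int_0^r(w^2+f^2H)\,\rho\,d\rho .$$
Varying $a$ in (13) gives $\kappa'=wf$ in distributions on $(0,\infty)$.

To vary $f$, let $\eta$ be bounded and measurable with compact support in $(0,\infty)$, and put
$$f_\varepsilon(r)=f(r)\exp\Big(-\varepsilon\int_r^\infty\eta\Big).$$
This is admissible for $\varepsilon\ge0$ if $\eta\ge0$. It is admissible for small $\varepsilon$ of either sign if $\eta$ vanishes outside $\{f'\ge\delta\}$ for some $\delta>0$. Indeed, in both cases $f_\varepsilon$ is nondecreasing and equals $f$ for large $r$. From (13),
$$\frac12\,\frac d{d\varepsilon}I(f_\varepsilon,a)\Big|_{\varepsilon=0}=\int_0^\infty\eta\,(rwf-P)\,dr .$$
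Thus $rwf\ge P$ a.e., with equality a.e. on $\{f'>0\}$. On $\{f'=0\}$ we have $w=0$, because $a\ge0$. Hence $rwf=P_+$, and
$$\kappa'=\frac{P_+}r,\qquad H'=\frac{P_+}r-(1-\lambda)ff',\qquad P'=\frac{P_+^2}{rf^2}+rf^2H,\tag{17}$$
where the last equation holds on $\{f>0\}$.

*Claim: if $r_1>0$, $f(r_1)>0$ and $P(r_1)\le0$, then $f=1$ and $\kappa=H=0$ on $[r_1,\infty)$.*

First we show that $H(r_1)\le0$. Otherwise $P'(r_1)>0$, so $P<0$ on a maximal interval $(r_0,r_1)$, and $P(r_0)=0$. On this interval $H'\le0$, so $H>0$, and therefore $P'\ge0$. This contradicts $P<0$.

Next, (17) gives $(P_++H_+)'\le C(P_++H_+)$ on compact subsets of $[r_1,\infty)$. By Gronwall's lemma, $P\le0$ and $H\le0$ on $[r_1,\infty)$. So $\kappa$ is constant there, and it vanishes because $\kappa\in L^2(r\,dr)$. Then $\frac{1-\lambda}2(1-f^2)=H\le0$, which proves the claim.

By the claim, $P>0$ on $\{0<f<1\}$. On that set,
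$$f'=\frac{af}r+\frac P{rf}>\frac{af}r .$$
On $\{f=0\}$ there is nothing to prove.

It remains to consider the set $\{f=1\}$. Since $\min I<n$, (13) shows that $f\not\equiv1$. So if this set is nonempty, it equals $[r_1,\infty)$ for some $r_1>0$. There $w=0$, so $P\le0$. The claim gives $\kappa=H=0$ there, and hence $a$ is constant there.

Suppose this constant is positive. As $r\uparrow r_1$ we have $P_+\to0$, so
$$H'\le\frac{P_+-(1-\lambda)af^2}r<0$$
just to the left of $r_1$. There $H>0$, hence $P'>0$, and so $P<P(r_1)\le0$. This contradicts $P>0$ on $\{0<f<1\}$. Therefore $a=0$ on $\{f=1\}$, and the inequality holds on this set as well. ∎

For the radial vortex itself, the inequality $f'>af/r$ is due to Gustafson and Sigal [9]. What we need is that it holds for minimizers of the relaxed problem.

Let $(f,a)$ be as in Lemma 8. Then $af/r\in L^2(r\,dr)$, so $f(0+)=0$, and
$$I(f,a)=F(f,a):=\int_0^\infty\Big[f'^2+\frac{a^2f^2}{r^2}+\Big(\frac{a'}r\Big)^2+U(f)\Big]r\,dr .$$
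The pair $\big(fe^{in\theta},\frac{n-a}re_\theta\big)$ lies in $H^1_{\rm loc}$; for the potential this follows from Hardy's inequality. Its energy is $2\pi F(f,a)$, and its degree is $-\int_0^\infty(a(1-f^2))'\,dr=n$. By (16), it is a global minimizer in degree $n$, and
$$E_n=2\pi\min_{\mathcal R_n}I .$$

### 5.4. Uniqueness of the profile

Such a pair solves the radial Euler–Lagrange equations
$$f''+\frac{f'}r=\frac{a^2}{r^2}f-\frac\lambda2(1-f^2)f,\qquad\Big(\frac{a'}r\Big)'=\frac{f^2a}r,$$
so it is smooth on $(0,\infty)$. A zero of $f$ or $a$ at some $r>0$ would be a double zero of a nontrivial solution of a linear ODE. Hence $f,a>0$.

By Lemma 8, $f'>0$. So $f<1$, and $f'>af/r$ everywhere. The function $-a'/r$ is strictly decreasing and lies in $L^2(r\,dr)$, so it is positive. Finally, $a(\infty)=0$ because $F<\infty$.

We may therefore define diffeomorphisms $T:(0,1)\to\mathbb R$ and $S:(0,n)\to\mathbb R$ by
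$$f(e^{T(t)})=t,\qquad a(e^{S(z)})=z.$$
A change of variables and the layer-cake formula give
$$F=\int_0^1\frac{dt}{T'}+\int_0^1\!\!\int_0^n4tz\,\big(S(z)-T(t)\big)_+\,dz\,dt+\int_0^n\frac{e^{-2S}}{-S'}\,dz+\frac\lambda2\int_0^1t(1-t^2)e^{2T}dt .$$
Every term is convex in $(T,S)$. The third is strictly convex in $S$, and the fourth is strictly convex in $T$. This is displacement convexity in the sense of McCann [14], in the variable $\log r$.

If two different profiles minimized $I$, their midpoint in the variables $(T,S)$ would define a pair in $\mathcal R_n$ with $I\le F<\min I$. So $I$ has exactly one minimizer $(f_n,a_n)$ with $0\le a\le n$.

### 5.5. The equality case

Let $(\psi,A)$ be any minimizer of degree $n$. Then $u\le1$. In (16), we must have $(f,\bar a)=(f_n,a_n)$, and both remainder terms must vanish.

Since $0<a_n<n$, we have $a=a_n$. Since $f_n'>a_nf_n/r$, we have $c<1$. Hence $m_u=m_f$. The Brothers–Ziemer theorem, applied to $1-u$, gives $u=f_n(|x|)$ after a translation.

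The other remainder gives $Y=-c(u)\nabla u=-\frac{a_nf_n}re_r$, that is,
$$\operatorname{Im}(\bar\psi\nabla_A\psi)=\frac{a_nf_n^2}r\,e_\theta .$$
So the unimodular function $\omega=\psi/\psi_n\in H^1_{\rm loc}(\mathbb R^2\setminus\{0\})$ satisfies
$$\nabla\omega=i(A-A_n)\,\omega .$$
It follows that $\operatorname{curl}(A-A_n)=0$ away from the origin. As this curl lies in $L^2$, it vanishes on the whole plane. Thus $A=A_n+\nabla\chi$ with $\chi\in H^2_{\rm loc}$, and $\omega e^{-i\chi}$ is constant. So $(\psi,A)$ is gauge equivalent to $(\psi_n,A_n)$.

### 5.6. Strict binding

Let $n'=tn$ be an integer with $t>1$, and put
$$\tilde f(r)=f_n(r/\sqrt t),\qquad\tilde a(r)=t\,a_n(r/\sqrt t).$$
Then $(\tilde f,\tilde a)\in\mathcal R_{n'}$. Every term of (13) is multiplied by $t$, except the $w^2$ term, which becomes
$$\int_0^\infty\Big(f_n'-t\,\frac{a_nf_n}r\Big)_+^2r\,dr\ \le\ \int_0^\infty w^2\,r\,dr\ <\ t\int_0^\infty w^2\,r\,dr .$$
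Hence $E_{n'}<tE_n$. This completes the proof of Theorem 2. ∎
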